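\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ly}{\mathcal{L}}
\newcommand{\DC}{\mathrm{DC}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Non-Perturbative Localization Forces Analyticity]{Non-Perturbative Localization Forces Analyticity for Quasi-Periodic Long-Range Operators on $\ell^2(\mathbb{Z}^d)$}
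\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the converse of the Bourgain--Jitomirskaya theorem. A long-range operator on $\ell^2(\Z^d)$ with cosine potential and $C^{1,\nu}$ symbol has a localization threshold independent of the frequency if and only if its hopping decays exponentially and is supported on a line. For every other hopping and almost every coupling, it has absolutely continuous spectrum for a positive measure set of Diophantine frequencies, and the dual Schr\"odinger operator has point spectrum. For the hopping $|m|^{-s}$ with $s>d+1$, this happens at every coupling and in every open set of frequencies.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the quasi-periodic long-range operator
\begin{equation}\label{longrange}
(L_{\lambda,V,\alpha,\theta}\psi)(n)=\sum_{m\in\Z^d}\widehat V_m\psi(n-m)+2\lambda\cos2\pi(\theta+\langle n,\alpha\rangle)\psi(n),\quad n\in\Z^d,
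\end{equation}
with coupling $\lambda>0$, frequency $\alpha\in\T^d$ and phase $\theta\in\T$. The hopping $\widehat V_m$ is the sequence of Fourier coefficients of a real function $V$ on $\T^d$, called the symbol. We assume throughout that $V\in C^{1,\nu}(\T^d,\R)$ for some $\nu\in(0,1]$. This holds whenever $|\widehat V_m|\le C|m|^{-s}$ with $s>d+1$. Up to the factor $\lambda$, the Aubry dual of \eqref{longrange} is the Schr\"odinger operator with potential $\lambda^{-1}V$, where we write
\begin{equation}\label{schr}
(H_{V,\alpha,x}u)(n)=u(n+1)+u(n-1)+V(x+n\alpha)u(n),\quad n\in\Z .
\end{equation}

\subsection{Non-perturbative localization}
For $\kappa\in(0,1)$ and $\tau>d$, set
\[
\DC_d(\kappa,\tau)=\{\alpha\in\T^d:\ \|\langle m,\alpha\rangle\|_{\R/\Z}>\kappa|m|^{-\tau}\text{ for all }m\in\Z^d\setminus\{0\}\},
\]
and let $\DC_d$ be the union of these sets. A localization theorem for \eqref{longrange} asserts pure point spectrum for $\lambda>\lambda_0$ and almost every $\theta$. It is \emph{perturbative} if $\lambda_0$ depends on $\kappa$ and $\tau$, and \emph{non-perturbative} if one $\lambda_0$ serves all of $\DC_d$.

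For the almost Mathieu operator, Jitomirskaya \cite{J} proved non-perturbative localization with the optimal threshold. Bourgain and Jitomirskaya \cite{BJ} then treated $d=1$ and any real analytic $V$. They found $\lambda_0(V)$ such that, for $\lambda>\lambda_0(V)$ and $\alpha\in\DC_1$, the operator $L_{\lambda,V,\alpha,\theta}$ has pure point spectrum for almost every $\theta$, and $H_{V/\lambda,\alpha,x}$ has purely absolutely continuous spectrum for almost every $x$. Non-perturbative versions of Eliasson's reducibility theorem \cite{E} followed \cite{P,AJ,HY}.

Beyond one-dimensional exponentially decaying hopping, the localization theorems for \eqref{longrange} are perturbative. See Ge--You \cite{GY} for analytic symbols on $\T^d$, Shi--Wen \cite{SW} and Cai--Lv--Shan--Wang \cite{CLSW} for power-law hopping, and Cai \cite{C} for the dual operator. Examples show that the dependence on $\kappa$ cannot always be removed. Bourgain \cite{B} found point spectrum for small two-frequency trigonometric potentials and a positive measure set of frequencies. To our knowledge, the observation that some smooth one-frequency potentials are also counterexamples goes back to Avila and Krikorian; compare the discussion in \cite{AJ}.

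These examples do not tell us \emph{which} hoppings admit a non-perturbative theorem. In particular, they leave the question open for the power-law Aubry--Andr\'e model $\widehat V_m=|m|^{-s}$ studied in physics \cite{DRS}. We answer it for all $C^{1,\nu}$ symbols: the theorem of Bourgain and Jitomirskaya already covers every possible case.

\begin{theorem}\label{main1}
Let $V\in C^{1,\nu}(\T^d,\R)$. The following are equivalent.
\begin{enumerate}[label=(\Alph*)]
\item\label{A} $V(x)=f(\langle m,x\rangle)$ for some $m\in\Z^d$ and some real analytic $f\colon\T\to\R$. That is, the hopping decays exponentially and is supported on a line through the origin.
\item\label{B} There is $\lambda_0$ such that $L_{\lambda,V,\alpha,\theta}$ has pure point spectrum for all $\lambda>\lambda_0$, all $\alpha\in\DC_d$ and almost every $\theta$.
\item\label{C} For a set of $\lambda$ of positive measure and almost every $\alpha$, there is $\theta$ such that $L_{\lambda,V,\alpha,\theta}$ has no absolutely continuous spectrum.
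\item\label{D} For a set of $\lambda$ of positive measure and almost every $(\alpha,x)$, the operator $H_{V/\lambda,\alpha,x}$ has no eigenvalues.
\end{enumerate}
\end{theorem}

For $d=1$, the equivalence of \ref{A} and \ref{D} characterizes real analyticity by spectral type alone. No Gevrey potential and no quasi-analytic potential satisfies \ref{D} unless it is analytic.

The new implications come from an existence theorem for extended states.

\begin{definition}
A frequency $\alpha\in\DC_d$ is \emph{metallic} for $(\lambda,V)$ if $L_{\lambda,V,\alpha,\theta}$ has nonempty absolutely continuous spectrum for every $\theta$, and $H_{V/\lambda,\alpha,x}$ has an exponentially decaying eigenfunction for almost every $x$.
\end{definition}

\begin{theorem}\label{main2}
Suppose that $V\in C^{1,\nu}(\T^d,\R)$ is not of the form \ref{A}.
\begin{enumerate}[label=(\roman*)]
\item For almost every $\lambda>0$, every neighborhood of $0\in\T^d$ contains a positive measure set of metallic frequencies.
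\item If $d=1$, then for every open interval $\mathcal O\subset\T$ there is $\lambda_*$ such that, for almost every $\lambda>\lambda_*$, the interval $\mathcal O$ contains a positive measure set of metallic frequencies.
\end{enumerate}
\end{theorem}

For positive power-law hopping no coupling has to be excluded.

\begin{theorem}\label{main3}
Let $\widehat V_m=|m|^{-s}$ for $m\ne0$, with $s>d+1$. For every $\lambda>0$, every nonempty open subset of $\T^d$ contains a positive measure set of metallic frequencies.
\end{theorem}

\begin{remark}
For symbols of high finite regularity, \cite[Corollary 1.1]{CLSW} gives polynomial dynamical localization on $\DC_d(\kappa,\tau)$ above a threshold depending on $\kappa$. By Theorem~\ref{main2}, the best such threshold tends to infinity as $\kappa\to0$ for \emph{each} symbol not of the form \ref{A} and each $\tau>d$. Indeed, $\bigcup_\kappa\DC_d(\kappa,\tau)$ has full measure.
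\end{remark}

\begin{remark}
We do not know whether the null set of couplings in Theorem~\ref{main2} can be nonempty. At metallic frequencies we describe only a part of the spectrum.
\end{remark}

\subsection{Novelty of the proof}
Take $\alpha$ with large denominator $q$, very near a fixed rational. The upper eigenfunctions of the $q$-periodic operator \eqref{schr} are then trapped in a well and tunnel with amplitude $e^{-cq}$. If an upper eigenvalue varies with $x$ by as much as $e^{-o(q)}$, this variation should defeat the tunneling. Such a competition is familiar from the adiabatic theory of Fedotov and Klopp \cite{FK}. Two things have to be proved.

The first is that the variation is present for \emph{every} $V$ not of the form \ref{A}. Non-analyticity gives $|\widehat V_q|\ge e^{-o(q)}$ along a sequence, and this coefficient is visible in the trace of the periodic matrix. But the trace involves all eigenvalues, and the trapped ones depend nonlinearly on $V$, so cancellations could hide the variation from them. Theorem~\ref{rigid} excludes this. We restrict a difference of heat traces to a hyperbola in the complexified plane of time and coupling, and apply a Phragm\'en--Lindel\"of theorem. The hyperbola was suggested by the Jost--Lehmann--Dyson representation in quantum field theory \cite{Dy}.

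The second is that such a variation produces true eigenfunctions, although $V$ is only $C^{1,\nu}$ and neither large deviation theorems nor semi-algebraic methods are available. This is the finite-volume criterion of Theorem~\ref{criterion}. Its key is Lemma~\ref{wegner}, a Wegner estimate for those approximate eigenfunctions whose energy moves with the phase. It needs no information on level spacings. The removal of double resonances by varying the frequency goes back to Bourgain and Goldstein \cite{BG}. Discarding energies to compensate for low regularity appears in \cite{CGS,K}, and the passage from point spectrum to dual absolutely continuous spectrum is in the spirit of \cite{GJLS}.

Section~2 contains the tools we use. Section~3 estimates resonances, and Section~4 proves the criterion. Section~5 is devoted to the rigidity of periodic eigenvalues. The main theorems are proved in Section~6.

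\section{Preliminaries}
We write $e(t)=e^{2\pi it}$, and $e_1,\dots,e_d$ for the standard basis of $\R^d$. The letters $C,c>0$ denote constants that may change from line to line. For an interval $I\subset\Z$, let $H_I$ be the restriction of $H_{V,\alpha,x}$ to $I$, and let $G_I=(H_I-z)^{-1}$ and $P_I(z)=\det(H_I-z)$. The determinant of the empty interval is $1$.

Since $L_{\lambda,V,\alpha,\theta}=\lambda L_{1,V/\lambda,\alpha,\theta}$, we take $\lambda=1$ in Sections 2--4 and drop it from the notation.

\subsection{Lyapunov exponent and determinants}
For $z=E+i\eta$ with $\eta>0$, put $m(x)=G_{[0,\infty)}(0,0)$. The Lyapunov exponent is
\begin{equation}\label{thouless}
\Ly_\alpha(z)=-\int_{\T^d}\log|m(x)|\,dx=\int\log|z-t|\,d\mathcal N_\alpha(t),
\end{equation}
where $\mathcal N_\alpha$ is the phase-averaged density of states. Thus $\Ly_\alpha(E+i\eta)$ increases with $\eta$ and is $\eta^{-1}$-Lipschitz in $E$. Moreover,
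\begin{equation}\label{defD}
D_\alpha(E,\eta)\coloneqq\Ly_\alpha(E+2i\eta)-\Ly_\alpha(E+i\eta)\ge0,\qquad\int_\R D_\alpha(E,\eta)\,dE=\pi\eta .
\end{equation}
We also use the standard identities
\begin{equation}\label{prod}
|G_{[a,\infty)}(a,b+1)|=\prod_{n=a}^{b+1}|m(x+n\alpha)|=\frac{|G_{[a,\infty)}(b+1,b+1)|}{|P_{[a,b]}(z)|}.
\end{equation}
Set $\sigma_0=1/(2d+4)$.

\begin{Lemma}\label{det}
Let $\alpha\in\DC_d(\kappa,d+1)$, $|E|\le\|V\|_\infty+3$ and $0<\eta\le1$. For every $x$ and every interval $I$ of at most $\ell$ sites,
\[
\big|\log|P_I(E+i\eta)|-|I|\,\Ly_\alpha(E+i\eta)\big|\le C\kappa^{-1}\eta^{-3}\ell^{1-\sigma_0}.
\]
\end{Lemma}
\begin{proof}
Diagonal entries of the resolvent have modulus between $c\eta$ and $\eta^{-1}$, and $m$ is $C\eta^{-2}$-Lipschitz. So $\log|m|$ is $C\eta^{-3}$-Lipschitz. By \eqref{prod}, it is enough to estimate its Birkhoff sums over $I$. Replacing it by its Fej\'er mean of order $K$ and summing geometric series gives the error
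$C\eta^{-3}(\ell K^{-1}\log K+\kappa^{-1}K^{2d+1})$. Take $K\approx\ell^{1/(2d+3)}$.
\end{proof}

\subsection{Subharmonic functions}
We use two classical results.

First, let $u_q$ be subharmonic functions on a plane domain that are locally uniformly bounded above, and let $u$ be the upper semicontinuous regularization of $\limsup u_q$. Then $u$ is subharmonic or identically $-\infty$, and $u=\limsup u_q$ outside a polar set. Also $\limsup\max_Fu_q\le\max_Fu$ for every compact $F$ \cite[Section 3.4]{R}. Polar subsets of $\R$ have measure zero.

Second, let $v\ge0$ be superharmonic on $\{\Re w>0\}$. The Ahlfors--Heins theorem \cite{AH} states that $v(t)/t\to\inf_w v(w)/\Re w$ as $t\to+\infty$ outside a set of finite logarithmic measure.

Let $\Pi=\{z:|\Im z|<\pi/2\}$ and $h(z)=\Re\cosh z$, a positive harmonic function on $\Pi$.

\begin{Lemma}\label{PL}
Let $u$ be subharmonic on $\Pi$ with $u\le Kh$, where $K>0$, and let $b>0$. Suppose that $u\le-bh$ on a set $\mathcal S\subset\R$ that has infinite measure in each of the two half-lines. Then $u\le-bh$ on $\Pi$.
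\end{Lemma}
\begin{proof}
In the variable $w=e^z$ we have $2h=\Re w+\Re w^{-1}$. The function $v=Kh-u$ is nonnegative and superharmonic. With $\mu=(K+b)/2$, it satisfies $v(t)\ge\mu(t+t^{-1})$ for $t\in e^{\mathcal S}$. The Ahlfors--Heins theorem gives $v\ge\mu\Re w$. Applying it again to $v-\mu\Re w$ in the variable $w^{-1}$ gives $v-\mu\Re w\ge\mu\Re w^{-1}$. Hence $v\ge(K+b)h$.
\end{proof}

\subsection{Aubry duality}
\begin{Lemma}\label{dual}
Let $\alpha\in\DC_d$, and let $X\subset\T^d$ have positive measure. For $x\in X$ let $\psi_x$ be a normalized eigenfunction of $H_{V,\alpha,x}$ with eigenvalue $E(x)$, both measurable in $x$. Suppose that $|\psi_x(n)|\le Ce^{-c|n|}$ uniformly on $X$, and that preimages of null sets under $E$ are null. Then $\alpha$ is metallic.
\end{Lemma}
\begin{proof}
By ergodicity, the translates $X+n\alpha$ cover almost all of $\T^d$. This gives the eigenfunctions for almost every $x$.

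The Fourier transform turns $L_{V,\alpha,\theta}$ into the operator
\[
(\widehat L_\theta g)(y)=V(y)g(y)+e(\theta)g(y+\alpha)+e(-\theta)g(y-\alpha)
\]
on $L^2(\T^d)$. Extend $f\in L^2(X)$ by zero and put
\[
(U_\theta f)(y)=\sum_{n\in\Z}e(-n\theta)f(y-n\alpha)\psi_{y-n\alpha}(n).
\]
Then $U_\theta$ is bounded and norm continuous in $\theta$, and the eigenvalue equation gives $\widehat L_\theta U_\theta f=U_\theta(Ef)$. For every Borel null set $Z\subset\R$ it follows that
\[
\mathbf 1_Z(\widehat L_\theta)U_\theta f=U_\theta(\mathbf 1_Z(E)f)=0 .
\]
So the range of $U_\theta$ lies in the absolutely continuous subspace. The function $\theta\mapsto U_\theta\mathbf 1_X$ has a nonzero Fourier coefficient, so it is nonzero on an open set. Finally, $L_{V,\alpha,\theta}$ is unitarily equivalent to $L_{V,\alpha,\theta+\langle n,\alpha\rangle}$ for all $n\in\Z^d$, and these phases are dense.
\end{proof}

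\section{Fast energies and their resonances}
The \emph{slope} of a real unit vector $\varphi\in\ell^2(\Z)$ at $(x,\alpha)$ is
\[
\sum_n\partial_1V(x+n\alpha)\varphi(n)^2 .
\]

\begin{definition}
Let $M\ge2$ be an integer, $\gamma\in(0,1]$ and $\delta>0$. The triple $(x,\alpha,E)$ is \emph{$(M,\gamma,\delta)$-fast} if there is a real unit vector $\varphi$ supported in $[-M,M]$ such that $\|(H_{V,\alpha,x}-E)\varphi\|\le\delta$ and the slope of $\varphi$ has modulus at least $\gamma$.
\end{definition}

\subsection{A Wegner estimate}
Set $C_1=2+2/\nu$.

\begin{Lemma}\label{wegner}
There is $C_*=C_*(V)$ with the following property. Let $\omega=\gamma/(C_*M^2)$ and $|\zeta|\le\omega$, and let $E\colon[0,1]\to\R$ be $\omega$-Lipschitz. Then for all $x,\alpha$,
\[
\big|\{t\in[0,1]:(x+te_1,\alpha+\zeta te_1,E(t))\text{ is }(M,\gamma,\delta)\text{-fast}\}\big|\le C(M/\gamma)^{C_1}\delta .
\]
\end{Lemma}
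\begin{proof}
Let $\mathcal A(t)$ be the restriction to $[-M,M]$ of $H_{V,\alpha+\zeta te_1,x+te_1}-E(t)$. Fix an interval $J\subset[0,1]$ of length at most $\omega^{1/\nu}$ and a point $t_0\in J$. Let $B$ be the diagonal matrix with entries $\partial_1V(x+n\alpha+(1+n\zeta)t_0e_1)$, $|n|\le M$. For $t,t'\in J$, if $C_*$ is large,
\begin{equation}\label{lin}
\|\mathcal A(t)-\mathcal A(t')-(t-t')B\|\le CM\omega|t-t'|\le\frac{\gamma}{20M}|t-t'| .
\end{equation}
Likewise, the slope of any unit vector $\varphi$ supported in $[-M,M]$, taken at a time $t\in J$, is within $\gamma/2$ of $\langle\varphi,B\varphi\rangle$.

Suppose that $J$ contains $2M+2$ fast times $t_j$ with mutual distances at least $40M\delta/\gamma$, and let $\varphi_j$ be the corresponding vectors. By self-adjointness,
\[
|\langle\varphi_j,(\mathcal A(t_j)-\mathcal A(t_k))\varphi_k\rangle|\le2\delta .
\]
So \eqref{lin} gives $|\langle\varphi_j,B\varphi_k\rangle|\le\gamma/(10M)$ for $j\ne k$, whereas $|\langle\varphi_j,B\varphi_j\rangle|\ge\gamma/2$. The matrix $(\langle\varphi_j,B\varphi_k\rangle)$ is therefore strictly diagonally dominant, hence invertible. This is impossible, since its rank is at most $2M+1$.

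Thus the fast times in $J$ are covered by $2M+1$ intervals of length $80M\delta/\gamma$. It remains to cover $[0,1]$ by at most $2\omega^{-1/\nu}$ intervals $J$.
\end{proof}

\subsection{Regular energies}
From now on $N,N',N_1,N_2$ denote large powers of $2$. For $N=2^j$ put $\eta_N=2^{-\lfloor\sigma_0j/12\rfloor}$.

\begin{definition}
The triple $(x,\alpha,E)$ is \emph{$N$-regular} if
\begin{enumerate}[label=(\alph*)]
\item $D_\alpha(E,\eta_N)\le\eta_N^{1/2}$;
\item $\dist(E,\sigma(H_I))\ge N^{-4}$ for every interval $I\subset\{N/2\le|n|\le4N\}$ of $\lfloor\sqrt N\rfloor$ sites.
\end{enumerate}
\end{definition}

Let $Y(N,M,\gamma)$ be the set of $(x,\alpha)\in\T^{2d}$ for which there exist $E,E',x'$ with $|x'-x|\le N^{-5}$ and $|E'-E|\le N^{-5}$, such that $(x,\alpha,E)$ is $(M,\gamma,N^{-5})$-fast and $(x',\alpha,E')$ is not $N$-regular. This set and the similar sets below are built from Borel sets and their projections, so they are Lebesgue measurable. Put $\vartheta=\sigma_0/(100C_1)$.

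\begin{Lemma}\label{rare}
If $N$ is large and $M/\gamma\le N^\vartheta$, then $|Y(N,M,\gamma)|\le N^{-\vartheta}$.
\end{Lemma}
\begin{proof}
Suppose first that (a) fails at $E'$. Then $D_\alpha(E,\eta_N)>\eta_N^{1/2}/2$. For fixed $\alpha$, by \eqref{defD} and the Lipschitz bound, such energies $E$ are covered by $CN^5\eta_N^{1/2}$ intervals of length $N^{-5}$. If $E_0$ is the midpoint of the interval containing $E$, then $(x,\alpha,E_0)$ is $(M,\gamma,2N^{-5})$-fast. Lemma~\ref{wegner}, with $\zeta=0$ and constant energy, bounds the measure of these $x$ by $C(M/\gamma)^{C_1}\eta_N^{1/2}$.

Suppose next that (b) fails at $(x',E')$ for an interval $I$. Then $(x,\alpha,\lambda_k)$ is $(M,\gamma,3N^{-4})$-fast for one of the ordered eigenvalues $\lambda_k=\lambda_k(x,\alpha)$ of $H_I$. Fix $I$, $k$ and $n\in I$, and consider the measure-preserving flow
\[
(x,\alpha)\mapsto(x+te_1,\ \alpha-te_1/n).
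\]
It keeps $x+n\alpha$ fixed, so $\lambda_k$ is $CN^{-1/2}$-Lipschitz along it. Lemma~\ref{wegner} applies with $\zeta=-1/n$. Averaging over $t\in[0,1]$ bounds the measure of this event by $C(M/\gamma)^{C_1}N^{-4}$. There are at most $N^2$ pairs $(I,k)$.

The total is at most $C(M/\gamma)^{C_1}(\eta_N^{1/2}+N^{-2})\le N^{-\vartheta}$.
\end{proof}

Fix $c_0>0$, put $c_1=c_0/20$, and let $N_1$ be large in terms of $V$ and $c_0$. We say that $(x,\alpha,E)$ is \emph{regular up to $N$} if it is $N'$-regular for all $N_1\le N'\le N$ and
\begin{equation}\label{init}
\alpha\in\DC_d(N_1^{-\sigma_0/8},d+1),\qquad\Ly_\alpha(E+i\eta_{N_1})\ge c_0/2 .
\end{equation}

\begin{Lemma}\label{decay}
Let $\psi$ be a normalized eigenvector of $H_{[-N,N]}$ with eigenvalue $E$. If $(x,\alpha,E)$ is regular up to $N$, then $|\psi(n)|\le e^{c_1(N_1-|n|)}$ for all $n$.
\end{Lemma}
\begin{proof}
Let $N_1\le N'\le N$, $\eta=\eta_{N'}$ and $\ell=\lfloor\sqrt{N'}\rfloor$. Summing (a) over the scales up to $N'$ gives
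\[
\Ly\coloneqq\Ly_\alpha(E+i\eta)\ge c_0/2-C\eta_{N_1}^{1/2}\ge c_0/3 .
\]
For intervals of at most $\ell$ sites, the error in Lemma~\ref{det} at $E+i\eta$ and at $E+2i\eta$ is $O(\ell^{1-\sigma_0/4})$.

Let $I=[a,b]$ be an interval as in (b) at scale $N'$. For real $t$ with $|t|\ge N'^{-4}$ we have
\[
\log\frac{t^2+\eta^2}{t^2}\le C\log N'\cdot\log\frac{t^2+4\eta^2}{t^2+\eta^2}.
\]
Sum this over $t=E-\lambda_k$, where $\lambda_k$ runs through the eigenvalues of $H_I$. Lemma~\ref{det} and (a) yield
\[
\log|P_I(E)|\ge\ell\Ly-C\log N'\,\big(\ell\eta^{1/2}+\ell^{1-\sigma_0/4}\big)=\ell\Ly-o(\ell).
\]
On the other hand, $|P_{I'}(E)|\le|P_{I'}(E+i\eta)|\le e^{|I'|\Ly+o(\ell)}$ for subintervals $I'\subset I$. By Cramer's rule, at energy $E$,
\begin{equation}\label{green}
|G_I(n,a)|\le e^{-(n-a)\Ly+o(\ell)},\qquad|G_I(n,b)|\le e^{-(b-n)\Ly+o(\ell)} .
\end{equation}

Suppose that $w(n)=e^{c_1|n|}|\psi(n)|$ attains its maximum at a site $n$ with $|n|\ge N_1$. Choose $N'$ with $N'\le|n|<2N'$. Choose $I=[a,b]\subset[-N,N]$ as above, containing $n$, so that each endpoint of $I$ is either $\pm N$ or at distance at least $\ell/3$ from $n$. With $\psi(\pm(N+1))=0$,
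\[
\psi(n)=-G_I(n,a)\psi(a-1)-G_I(n,b)\psi(b+1).
\]
Now \eqref{green} gives $w(n)\le e^{-c_0\ell/10+c_1\ell}\max w<\max w$, a contradiction. So the maximum is attained in $|n|<N_1$, and $\max w\le e^{c_1N_1}$.
\end{proof}

\section{A criterion for absolutely continuous spectrum}
The following criterion involves one finite scale and no smallness or largeness of $V$.

\begin{theorem}\label{criterion}
There is $A=A(d,\nu)$ with the following property. Let $V\in C^{1,\nu}(\T^d,\R)$ and $c_0>0$, and let $R\ge R_0(V,c_0)$ be an integer. Let $Y_0\subset\T^{2d}$ have measure at least $1/R$. Suppose that for each $(x,\alpha)\in Y_0$ there is an energy $E=E(x,\alpha)$ such that
\[
(x,\alpha,E)\text{ is }(R,R^{-1},R^{-A})\text{-fast},\qquad\Ly_\alpha(E+iR^{-A})\ge c_0 .
\]
Then the projection of $Y_0$ to the $\alpha$ variable contains a positive measure set of metallic frequencies.
\end{theorem}

\begin{proof}
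Take large integers $A_1,A_2$ depending only on $d$ and $\nu$, and set $A=8A_1A_2$. Choose the scales
\[
R^{A_1}\le N_1<2R^{A_1},\qquad N_2=N_1^{A_2}.
\]
Then $R^{-A}\le N_2^{-7}$ for large $R$.

\medskip
\noindent\textbf{Step 1: The first scales.}
Remove from $Y_0$ the pairs for which $\alpha$ violates the Diophantine condition in \eqref{init}. They have measure at most $CN_1^{-\sigma_0/8}$. Remove also the sets $Y(N,R,R^{-1})$ for $N_1\le N\le N_2$. By Lemma~\ref{rare}, the remaining set $Y_1$ has measure at least $1/(2R)$ if $A_1$ is large. For $(x,\alpha)\in Y_1$,
\begin{equation}\label{step1}
(x',\alpha,E')\text{ is regular up to }N_2\quad\text{if }|x'-x|,\ |E'-E(x,\alpha)|\le N_2^{-5}.
\end{equation}
The second condition in \eqref{init} holds here by the monotonicity and the Lipschitz bound following \eqref{thouless}.

\medskip
\noindent\textbf{Step 2: A localized eigenvector with nonzero slope.}
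Divide each circle of $\T^{2d}$ in the $x_1$ direction into segments of length $r=N_2^{-6}$. Call a segment $J$ \emph{rich} if $|Y_1\cap J|\ge r/(4R)$. The rich segments fill a set of measure at least $1/(4R)$.

Fix a rich segment $J$, and omit its frequency $\alpha$ from the notation. Let $\lambda_k(x)$ be the ordered eigenvalues of $H_{[-N_2,N_2]}$. They are simple and $C^1$ in $x$, with bounded derivatives, and $\partial_1\lambda_k$ is the slope of the corresponding eigenvector. Call $k$ \emph{active} if $|\lambda_k(x)-E(x)|\le R^{-A}$ for some $x\in Y_1\cap J$. By fastness, every $x\in Y_1\cap J$ makes some $k$ active.

If $k$ is active, then by \eqref{step1}, at every point $x$ of $J$,
\begin{equation}\label{step2}
(x,\alpha,E')\text{ is regular up to }N_2\quad\text{if }|E'-\lambda_k(x)|\le N_2^{-5}/2 .
\end{equation}
By Lemma~\ref{decay}, the eigenvectors with active indices have at least half of their mass in $[-2N_1,2N_1]$. They are orthonormal, so there are at most $10N_1$ active indices.

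Suppose that every active $\lambda_k$ has oscillation at most $rN_1^{-2}$ on $J$, and fix $x_0\in J$. For each $x\in Y_1\cap J$, the triple $(x,\alpha,\lambda_k(x_0))$ is then $(R,R^{-1},2rN_1^{-2})$-fast for some active $k$. Lemma~\ref{wegner} gives
\[
|Y_1\cap J|\le CN_1\cdot R^{2C_1}\cdot rN_1^{-2}<r/(4R)
\]
if $A_1$ is large, a contradiction. So some active $\lambda_k$ oscillates by more than $rN_1^{-2}$. Consequently $|\partial_1\lambda_k|\ge N_1^{-2}/2$ on a subset of $J$ of length at least $crN_1^{-2}$.

We obtain a set $Y_2$ of measure at least $N_1^{-3}$, contained in the union of the rich segments. At each of its points, $H_{[-N_2,N_2]}$ has a real normalized eigenvector $\psi_{N_2}$ with slope of modulus at least $N_1^{-2}/2$, whose eigenvalue $E_{N_2}$ satisfies \eqref{step2}.

\medskip
\noindent\textbf{Step 3: All later scales.}
Put $\gamma=N_1^{-2}/8$ and $M_N=2N_1+\lceil\log^2N\rceil$. If $A_2$ is large, Lemma~\ref{rare} applies to $Y(N,M_N,\gamma)$ for all $N>N_2$, and these sets have total measure at most $N_1^{-3}/2$. Removing them from $Y_2$ leaves a set $Y_\infty$ of positive measure.

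Fix $(x,\alpha)\in Y_\infty$. For $N\ge N_2$ we construct real normalized eigenvectors $\psi_N$ of $H_{[-N,N]}$, with eigenvalues $E_N$, such that
\begin{equation}\label{ind}
|\psi_N(n)|\le e^{c_1(N_1-|n|)},\quad|E_{2N}-E_N|\le e^{-c_1N/2},\quad\|\psi_{2N}-\psi_N\|\le e^{-c_1\sqrt N/4}.
\end{equation}
All vectors are extended by zero. The first bound holds for $N=N_2$ by Lemma~\ref{decay}.

Suppose that the construction has reached the scale $N$. By \eqref{ind}, the slope of $\psi_N$ has modulus at least $2\gamma$, and
\[
\|(H_{V,\alpha,x}-E_N)\psi_N\|\le2e^{c_1(N_1-N)}\le e^{-c_1N/2}.
\]
So $H_{[-2N,2N]}$ has an eigenvalue $E_{2N}$ within $e^{-c_1N/2}$ of $E_N$. Let $\psi_{2N}$ be a real normalized eigenvector for it.

For $N_2<N'\le2N$, truncate $\psi_N$ to $[-M_{N'},M_{N'}]$ and normalize. The resulting vector shows that $(x,\alpha,E_{2N})$ is $(M_{N'},\gamma,N'^{-5})$-fast. Since $(x,\alpha)\notin Y(N',M_{N'},\gamma)$, this triple is $N'$-regular. The scales up to $N_2$ are covered by \eqref{step2}. Hence Lemma~\ref{decay} gives the first bound in \eqref{ind} for $\psi_{2N}$.

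For the last bound, consider the Wronskian
\[
W(n)=\psi_N(n)\psi_{2N}(n+1)-\psi_N(n+1)\psi_{2N}(n).
\]
We have $|W(N)|\le|\psi_N(N)|$ and $|W(0)-W(N)|\le|E_{2N}-E_N|$, so $|W(0)|\le2e^{-c_1N/2}$. Both vectors have most of their mass in $[-2N_1,2N_1]$, and one-step transfer matrices are bounded. So their data at the sites $0,1$ have norm at least $e^{-CN_1}$. Hence there is a real $\xi$, with $|\xi|\le e^{CN_1}$, such that
\[
|\psi_{2N}(n)-\xi\psi_N(n)|\le e^{CN_1-c_1N/2},\qquad n=0,1 .
\]
Propagating by transfer matrices gives the bound $e^{C\sqrt N-c_1N/2}$ for $|n|\le\sqrt N$. Outside this interval both vectors have norm at most $Ce^{-c_1\sqrt N/2}$. Thus $|\xi|=1+O(e^{-c_1\sqrt N/2})$. Changing the sign of $\psi_{2N}$ if necessary, we obtain \eqref{ind}.

\medskip
\noindent\textbf{Step 4: Conclusion.}
The limit of $\psi_N$ is a normalized eigenfunction $\psi_x$ of $H_{V,\alpha,x}$. It satisfies the first bound in \eqref{ind}, and its slope has modulus at least $2\gamma$. Let $E_\infty(x)$ be its eigenvalue. All choices were among finitely many simple eigenvalues and signs, so they can be made measurably. By Fubini's theorem, the section $X$ of $Y_\infty$ has positive measure for a positive measure set of $\alpha$. Fix such an $\alpha$.

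Divide $X$ into countably many pieces on each of which $x$ and $\psi_x$ vary very little. For $x$ and $x'=x+te_1$ in the same piece,
\[
(E_\infty(x')-E_\infty(x))\langle\psi_x,\psi_{x'}\rangle=\langle\psi_x,(H_{V,\alpha,x'}-H_{V,\alpha,x})\psi_{x'}\rangle .
\]
The right side has modulus at least $\gamma|t|$ if the pieces are small enough. So $|E_\infty(x')-E_\infty(x)|\ge\gamma|t|$. The preimage of a null set under $E_\infty$ therefore meets each line in the direction $e_1$ in a null set, and is itself null. Lemma~\ref{dual} completes the proof.
\end{proof}

\section{Rigidity of periodic eigenvalues}
Let $\Delta_q$ be the adjacency matrix of the cycle $\Z/q\Z$, $q\ge3$. Its spectrum lies in $[-2,2]$ and contains $2$. A sequence of nonnegative numbers is said to be $\ge e^{-o(q)}$ if it is at least $e^{-cq}$ for every $c>0$ and all large $q$ in the sequence.

Let $q$ run through an infinite set of integers, and let $D_q,D_q'$ be real diagonal $q\times q$ matrices of norm at most $K$. Let $E_k$ and $E_k'$ be the eigenvalues of $\Delta_q+\varepsilon D_q$ and $\Delta_q+\varepsilon D_q'$ in decreasing order. Fix $b>0$ and define
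\[
\delta_q(\varepsilon)=\max\{|E_k-E_k'|:\ \max(E_k,E_k')\ge2-b\},
\]
with $\max\emptyset=0$. The next theorem says that the eigenvalues near the top detect the difference of the traces.

\begin{theorem}\label{rigid}
Suppose that $|\tr(D_q-D_q')|\ge e^{-o(q)}$. Then for almost every $\varepsilon>0$, at least one of $\delta_q(\varepsilon)$ and $\delta_q(-\varepsilon)$ is $\ge e^{-o(q)}$ along a subsequence.
\end{theorem}

\begin{proof}
Let $\mathcal G$ be the Borel set of $\varepsilon>0$ for which the conclusion fails. For $\varepsilon\in\mathcal G$ there is $c(\varepsilon)>0$ such that $\delta_q(\pm\varepsilon)\le e^{-c(\varepsilon)q}$ for all large $q$. Suppose that $\mathcal G$ has positive measure, and let $\varepsilon_1>0$ be a density point.

Define the entire function
\[
F_q(a,w)=\tr e^{a(\Delta_q-2)+wD_q}-\tr e^{a(\Delta_q-2)+wD_q'} .
\]
If $\Re a\ge0$, the Hermitian parts of both exponents are at most $K|\Re w|$. Hence
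\begin{equation}\label{apriori}
|F_q(a,w)|\le2q\,e^{K|\Re w|}.
\end{equation}
If $a>0$ and $\varepsilon$ is real, pairing the eigenvalues gives
\begin{equation}\label{real}
|F_q(a,\varepsilon a)|\le q\big(e^{-ab}+a\,e^{aK|\varepsilon|}\delta_q(\varepsilon)\big).
\end{equation}
The diagonal entries of $e^{a(\Delta_q-2)}$ are all equal, and its trace is at least $1$ for $a>0$. Therefore
\begin{equation}\label{deriv}
|\partial_wF_q(a,0)|\ge q^{-1}|\tr(D_q-D_q')|,\qquad a>0 .
\end{equation}

By the hypothesis we can choose $r_q$ with
\[
\log q+\big|\log|\tr(D_q-D_q')|\big|=o(r_q),\qquad r_q=o(q).
\]
For $z\in\Pi$ set
\[
f_q(z)=F_q(r_q\cosh z,\ r_q\varepsilon_1\sinh z),\qquad u_q=r_q^{-1}\log|f_q| .
\]
On $\Pi$ we have $|\Re\sinh z|\le\Re\cosh z=h(z)$. So \eqref{apriori} gives $u_q\le K\varepsilon_1h+o(1)$. Let $u$ be the upper semicontinuous regularization of $\limsup u_q$. Then $u\le K\varepsilon_1h$.

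By \eqref{deriv}, $|f_q'(0)|\ge e^{-o(r_q)}$. Cauchy's inequality gives $\max_{|z|\le\rho}u_q\ge-o(1)$ for every fixed $\rho\in(0,1)$. Hence $\max_{|z|\le\rho}u\ge0$, and upper semicontinuity yields
\begin{equation}\label{u0}
u(0)\ge0 .
\end{equation}
In particular $u$ is subharmonic.

Let $\mathcal S=\{t\in\R:\varepsilon_1|\tanh t|\in\mathcal G\}$. For $t\in\mathcal S$, apply \eqref{real} with $a=r_q\cosh t$ and $\varepsilon=\varepsilon_1\tanh t$. Since $r_q=o(q)$, the second term is negligible, and $\limsup u_q(t)\le-b\cosh t$. Thus $u\le-bh$ almost everywhere on $\mathcal S$.

The map $t\mapsto\varepsilon_1\tanh t$ sends $[j,j+1]$, with bounded distortion, onto an interval whose length is comparable to its distance from $\varepsilon_1$. Since $\varepsilon_1$ is a density point, $|\mathcal S\cap[j,j+1]|\to1$ as $j\to\infty$. The set $\mathcal S$ is symmetric, so it has infinite measure in both half-lines. Lemma~\ref{PL} now gives $u(0)\le-b$, which contradicts \eqref{u0}.
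\end{proof}

\section{Metallic frequencies}

\subsection{From periodic eigenvalues to the criterion}
For a potential $V$ define the cyclic matrix
\[
K_q(x,\alpha)=\Delta_q+\diag\big(V(x+n\alpha)\big)_{0\le n<q},
\]
and let $E_k^q(x,\alpha)$ be its eigenvalues in decreasing order. They are $C$-Lipschitz in $x$ and $Cq$-Lipschitz in $\alpha$. If $q\alpha\in\Z^d$, then a cyclic permutation gives
\begin{equation}\label{cyclic}
E_k^q(x+\alpha,\alpha)=E_k^q(x,\alpha).
\end{equation}

\begin{Proposition}\label{variation}
Let $V\in C^{1,\nu}(\T^d,\R)$, $\alpha_0\in\mathbb Q^d$, $x_*\in\T^d$ and $E_*>\max\sigma(H_{V,\alpha_0,x_*})$. Suppose that along a sequence $q\to\infty$ there are
\begin{itemize}
\item frequencies $\alpha_q\in q^{-1}\Z^d$ with $|\alpha_q-\alpha_0|\le C/q$,
\item phases $x_q\to x_*$ and $x_q'=x_q+t_qe_i$, with $|t_q|\le1/q$ and $i$ fixed,
\item indices $k=k_q$,
\end{itemize}
such that $E^q_k(x_q,\alpha_q)\ge E_*$ and
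\[
\delta_q\coloneqq|E^q_k(x_q,\alpha_q)-E^q_k(x_q',\alpha_q)|\ge e^{-o(q)}.
\]
Then every neighborhood of $\alpha_0$ contains a positive measure set of metallic frequencies for $(1,V)$.
\end{Proposition}

\begin{proof}
Relabel the coordinates so that $i=1$. Choose $\mu>0$ with $\max\sigma(H_{V,\alpha_0,x_*})\le E_*-4\mu$. Let $\rho>0$ be small and fixed, and let $\ell=\lfloor\rho q\rfloor$. Consider $(x,\alpha)$ with
\begin{equation}\label{region}
|x-x_*|\le\rho,\qquad|\alpha-\alpha_q|\le q^{-2}.
\end{equation}
For $|n|\le\ell$, both $x+n\alpha$ and $x+(n+q)\alpha$ are within $C\rho$ of $x_*+n\alpha_0$. So if $\rho$ is small, the restrictions of $H_{V,\alpha,x}$ to $[0,\ell]$, and of $K_q(x,\alpha)$ to the arc $[-\ell,\ell]$ of the cycle, are bounded above by $E_*-3\mu$. By the Combes--Thomas estimate, their resolvents decay exponentially off the diagonal, uniformly for $\Re z\ge E_*-\mu$. This has two consequences.

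First, let $\varphi$ be a normalized eigenvector of $K_q(x,\alpha)$ with eigenvalue $E\ge E_*-\mu$. The resolvent formula on the arc gives $|\varphi(0)|+|\varphi(q-1)|\le e^{-cq}$. Regarding $\varphi$ as a vector on $\Z$ supported in $[0,q-1]$, we get
\begin{equation}\label{quasi}
\|(H_{V,\alpha,x}-E)\varphi\|\le2e^{-cq}.
\end{equation}

Second, let $z=E+i\eta$ with $E\ge E_*-\mu$. The quantity $|G_{[0,\infty)}(0,\ell+1)|$ is at most $\eta^{-1}$ for every phase. By the resolvent identity, it is at most $Ce^{-c\ell}\eta^{-1}$ for the phases in \eqref{region}. Integrating its logarithm in $x$ and using \eqref{thouless} and \eqref{prod}, we find
\begin{equation}\label{positive}
(\ell+2)\,\Ly_\alpha(E+i\eta)\ge c\rho^d\ell-C-\log\eta^{-1}.
\end{equation}

Now let $|y-x_q|+|\alpha-\alpha_q|\le c\,\delta_qq^{-2}$, with $c$ small. For large $q$, the segment from $y$ to $y+t_qe_1$ satisfies \eqref{region}. On it, $E_k^q(\cdot,\alpha)$ stays above $E_*-\mu$ and oscillates by at least $\delta_q/2$. As this function is Lipschitz, $|\partial_1E_k^q|\ge\delta_q/4$ on a subset of the segment of length at least $c\delta_q$.

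At a point of differentiability, $\partial_1E_k^q$ is the slope of some real normalized eigenvector $\varphi$. Indeed, let $\varphi$ be a limit point, as $t\to0$, of such eigenvectors $\varphi_t$ at $x+te_1$. Then divide by $t$ in
\[
\big(E_k^q(x+te_1)-E_k^q(x)\big)\langle\varphi,\varphi_t\rangle=\big\langle\varphi,(K_q(x+te_1)-K_q(x))\varphi_t\big\rangle .
\]

By Fubini's theorem, the pairs $(x,\alpha)$ obtained in this way contain a set $Y_0$ of measure at least $c\delta_q(c\delta_qq^{-2})^{2d-1}$. We can therefore choose an integer $R\ge q$, with $\log R=o(q)$, such that $|Y_0|\ge1/R$ and $\delta_q/4\ge1/R$. For large $q$ we have $2e^{-cq}\le R^{-A}$. By \eqref{quasi}, the triple $(x,\alpha,E_k^q(x,\alpha))$ is $(R,R^{-1},R^{-A})$-fast on $Y_0$. By \eqref{positive}, $\Ly_\alpha(E_k^q+iR^{-A})\ge c_0$ with $c_0>0$ independent of $q$. Theorem~\ref{criterion} applies for all large $q$, and the frequencies it produces are within $C/q$ of $\alpha_0$.
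\end{proof}

\subsection{Symbols that are not of the form \ref{A}}
For $v\in\Z^d\setminus\{0\}$, we call the closed curve $x+\R v\subset\T^d$ a \emph{rational line}. Put
\[
S_q(x,\alpha)=\sum_{n=0}^{q-1}V(x+n\alpha).
\]

\begin{Lemma}\label{lines}
Suppose that $V$ is not of the form \ref{A}. Then there are $v\in\Z^d\setminus\{0\}$ and a closed cube $Q$ such that $V$ is nonconstant on $x+\R v$ for every $x\in Q$, and $\osc_QS_q(\cdot,v/q)\ge e^{-o(q)}$ along a sequence of $q$.
\end{Lemma}
\begin{proof}
\textbf{Case 1:} Some restriction $g(t)=V(x_0+tv)$ is not real analytic. Then $|\widehat g(q)|\ge e^{-o(q)}$ along a sequence. The function $t\mapsto S_q(x_0+tv,v/q)$ has period $1/q$, and its $q$-th Fourier coefficient is $q\widehat g(q)$. So any small cube centered at $x_0$ works.

\medskip
\textbf{Case 2:} $V$ is analytic on every rational line. If the support of $\widehat V$ were contained in $\Z m$ with $m$ primitive, then $V=f(\langle m,\cdot\rangle)$. Restricting to a line with $\langle m,v\rangle=1$ would show that $f$ is analytic, contrary to the hypothesis. So the support contains linearly independent vectors $m_1,m_2$. Choose $v\in\Z^d$ with $\langle m_1,v\rangle=0\ne\langle m_2,v\rangle$. Then
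\[
\overline V(x)=\int_0^1V(x+tv)\,dt
\]
is a nonconstant $C^1$ function.

The set $U$ of $x$ such that $V$ is nonconstant on $x+\R v$ is open. It is also dense. Otherwise, for every $t$, the function $V(\cdot+tv)-V$ would vanish on a ball. Every point is joined to this ball by a rational line, on which the function is analytic. So it would vanish identically, contradicting $\langle m_2,v\rangle\ne0$.

Choose $Q\subset U$ on which $\nabla\overline V\ne0$. Since $q^{-1}S_q(\cdot,v/q)\to\overline V$ uniformly, $\osc_QS_q(\cdot,v/q)\ge cq$ for large $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Write $\varepsilon=1/\lambda$. Adding a constant to $V$ does not change the metallic frequencies. Neither does replacing $V$ by $-V$. Indeed, $L_{\lambda,-V,\alpha,\theta}=-L_{\lambda,V,\alpha,\theta+1/2}$, and $H_{-V,\alpha,x}$ is conjugate to $-H_{V,\alpha,x}$ by the multiplier $(-1)^n$.

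In both parts we first find a rational $\alpha_0$, frequencies $\alpha_q$ as in Proposition~\ref{variation}, and phases $x_q$ and $x_q'=x_q+t_qe_i$ with $|t_q|\le1/q$ and
\begin{equation}\label{tracediff}
|S_q(x_q,\alpha_q)-S_q(x_q',\alpha_q)|\ge e^{-o(q)}.
\end{equation}
We also find points $x_\pm$, each a limit of points of the orbits $x_q+\Z\alpha_q$, such that after adding a constant to $V$,
\begin{equation}\label{barrier}
\max\sigma(H_{\varepsilon V,\alpha_0,x_-})<2,\qquad\max\sigma(H_{-\varepsilon V,\alpha_0,x_+})<2
\end{equation}
for all $\varepsilon$ in an interval $(0,\varepsilon_0)$.

\medskip
\textbf{Part (i).} Take $v$ and $Q$ from Lemma~\ref{lines}, and let $\alpha_0=0$ and $\alpha_q=v/q$. Any two points of $Q$ are joined by $O(q)$ coordinate steps of length at most $1/q$. This gives \eqref{tracediff} with $x_q\in Q$. Along a subsequence, $i$ is fixed and $x_q\to x_0\in Q$. Add a constant so that $V(x_-)<0<V(x_+)$ at two points $x_\pm$ of $x_0+\R v$. Since $\max\sigma(H_{\pm\varepsilon V,0,x})=2\pm\varepsilon V(x)$, condition \eqref{barrier} holds with $\varepsilon_0=\infty$.

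\medskip
\textbf{Part (ii).} Now $d=1$ and $|\widehat V_q|\ge e^{-o(q)}$ along a sequence. Choose $q_0\ge3$ so large that $\mathcal O$ contains a point $\alpha_0\in q_0^{-1}\Z$, and such that $\widehat V_{q_0}\ne0$. Then $\overline V=q_0^{-1}S_{q_0}(\cdot,\alpha_0)$ is nonconstant. Add a constant so that $\overline V(x_-)<0<\overline V(x_+)$ for some $x_\pm$. The top of the spectrum of a periodic operator is its largest periodic eigenvalue. At zero coupling this eigenvalue is simple, with constant eigenvector. Hence
\[
\max\sigma(H_{\varepsilon V,\alpha_0,x})=2+\varepsilon\overline V(x)+O(\varepsilon^2),
\]
and \eqref{barrier} holds for some $\varepsilon_0>0$.

Choose $\alpha_q\in q^{-1}\Z$ with $1/q\le\alpha_q-\alpha_0\le2/q$. Its reduced denominator is at least $q/(2q_0)$, so the orbits $x+\Z\alpha_q$ become dense. The $q$-th Fourier coefficient of $S_q(\cdot,\alpha_q)$ is $q\widehat V_q$, which gives \eqref{tracediff} as before.

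\medskip
\textbf{Conclusion.} Let $\mathcal I\subset(0,\varepsilon_0)$ be a compact interval. Choose $b>0$ such that both maxima in \eqref{barrier} are less than $2-b$ for $\varepsilon\in\mathcal I$. By \eqref{tracediff}, Theorem~\ref{rigid} applies to
\[
D_q=\diag\big(V(x_q+n\alpha_q)\big),\qquad D_q'=\diag\big(V(x_q'+n\alpha_q)\big).
\]
So for almost every $\varepsilon\in\mathcal I$ there is a sign such that the following holds along a subsequence for the potential $\pm\varepsilon V$. Some eigenvalue $E_k^q$ differs by $\ge e^{-o(q)}$ at $x_q$ and $x_q'$, and is at least $2-b$ at one of them. After a possible interchange, this point is $x_q$.

By \eqref{cyclic}, we may translate $x_q$ and $x_q'$ by a common multiple of $\alpha_q$, so that $x_q\to x_\mp$. Proposition~\ref{variation} applies to $\pm\varepsilon V$, with $x_*=x_\mp$ and $E_*=2-b$. Exhausting $(0,\varepsilon_0)$ by countably many intervals $\mathcal I$ proves both parts.
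\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Assume \ref{A}. The case of constant $V$ is trivial, so let $m\ne0$. If $\alpha\in\DC_d$, then $\langle m,\alpha\rangle\in\DC_1$. Over the cosets of $\Z m$, the operator \eqref{longrange} is a direct sum of one-dimensional operators with symbol $f$, frequency $\langle m,\alpha\rangle$ and translated phases. Also $H_{V,\alpha,x}=H_{f,\langle m,\alpha\rangle,\langle m,x\rangle}$. So \ref{B} and \ref{D} follow from \cite{BJ}. Clearly \ref{B} implies \ref{C}. If \ref{A} fails, Theorem~\ref{main2}(i) shows that both \ref{C} and \ref{D} fail.
\end{proof}

\subsection{Power-law hopping}
When the hopping is positive, a Perron--Frobenius argument replaces Theorem~\ref{rigid}.

\begin{proof}[Proof of Theorem~\ref{main3}]
Replace $V$ by $V/\lambda$, and take $\widehat V_0=0$. Then all $\widehat V_m$ are nonnegative.

Let $q\alpha\in\Z^d$. In the discrete Fourier basis of $\Z/q\Z$, the matrix $K_q(x,\alpha)$ has entries
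\[
2\cos(2\pi j/q)\,\delta_{jj'}+\sum_{m:\ q\langle m,\alpha\rangle\equiv j-j'\ (\mathrm{mod}\ q)}\widehat V_m\,e(\langle m,x\rangle).
\]
Each off-diagonal entry is bounded in modulus by its value at $x=0$. Each diagonal entry is smaller than its value at $x=0$ by
\[
\sum_{m:\ \langle m,\alpha\rangle\in\Z}\widehat V_m\big(1-\cos2\pi\langle m,x\rangle\big).
\]
For $x=e_1/(2q)$ this sum is at least $2\widehat V_{qe_1}$. Replacing a top eigenvector of $K_q(x,\alpha)$, written in this basis, by its entrywise modulus, we conclude that
\begin{equation}\label{PF}
E_1^q(0,\alpha)-E_1^q\big(e_1/(2q),\alpha\big)\ge2\widehat V_{qe_1}\ge cq^{-s}.
\end{equation}

Choose a point $\alpha_0\in q_0^{-1}\Z^d$, with $q_0\ge3$, in the given open set, and let $x_*=e_1/(2q_0)$. We have $\max\sigma(H_{V,\alpha_0,x})=E_1^{q_0}(x,\alpha_0)$. So by \eqref{PF} there is $E_*$ with
\[
\max\sigma(H_{V,\alpha_0,x_*})<E_*<\max\sigma(H_{V,\alpha_0,0}).
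\]
Let $q$ run through the multiples of $q_0$, and put $\alpha_q=\alpha_0+e_1/q$. Take a finitely supported unit vector on which the quadratic form of $H_{V,\alpha_0,0}$ exceeds $E_*$. Testing $K_q(0,\alpha_q)$ on it shows that $E_1^q(0,\alpha_q)\ge E_*$ for large $q$.

Since $q_0\alpha_q=q_0e_1/q$ in $\T^d$, there are points $x_q\in\Z\alpha_q$ with $x_q\to x_*$. Put $x_q'=x_q+e_1/(2q)$. By \eqref{cyclic} and \eqref{PF}, the hypotheses of Proposition~\ref{variation} hold with $k=1$.
\end{proof}

\end{document}
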